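\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\providecommand\ufootnote[1]{{\let\thefootnote\relax\footnote[0]{#1}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cc}{\mathcal C}
\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Counterexamples to Treves' conjecture and to the Poincar\'e lemma on weakly $q$-concave $CR$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\ufootnote{\hskip-0.6cm {\it A.M.S. Classification}: 35N10, 32W10, 32V20, 32F10.\newline
{\it Key words}: Homotopy formula, Poincar\'e lemma, locally integrable structure, $CR$ manifold, $q$-complete domain.}

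On a $q$-concave $CR$ submanifold of $CR$ dimension $n$, the tangential Cauchy-Riemann equation is locally solvable in the small degrees $1\le r\le q-1$ and in the large degrees $n-q+1\le r\le n$. Local homotopy formulas in these degrees are due to Airapetyan and Henkin \cite{AH} and, with sharp estimates, to Barkatou and Laurent-Thi\'ebaut \cite{BL}. For compact manifolds, Br\"onnle, Laurent-Thi\'ebaut and Leiterer \cite{BLL} deduced global formulas in the large degrees, which show in particular that the cohomology is finite dimensional. Conversely, a suitable signature of the Levi form prevents solvability (see \cite{AFN,BH}). What decides solvability when the Levi form degenerates?

In 1983 Treves \cite{T} proposed a topological answer for the basic class of locally integrable structures of corank one, those having a single first integral $Z$. He conjectured that the Poincar\'e lemma holds in degree $r$ if and only if the fibers of $Z$ have, locally, no reduced homology in dimension $r-1$ (see \cite{BCH} for the background). Necessity was proved by Cordaro and Treves \cite{CoT}. Sufficiency was obtained by Mendoza and Treves \cite{MT} in degree one, and by Cordaro and Hounie \cite{CH1} in top degree. Proofs for all degrees were published by Chanillo and Treves \cite{ChT} for real-analytic structures, and by Cordaro and Hounie \cite{CH2} for smooth ones. Since then the conjecture has been regarded as a theorem.

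We show that it is false for smooth structures. For each $n\ge4$ we construct a structure of corank one on $\R^{n+1}$ for which the Poincar\'e lemma fails in all the degrees $2\le r\le n-1$, although a homeomorphism transforms its first integral into a linear function (cf.\ Theorem \ref{treves}). Hence no condition on the topology of the map $Z$ can characterize solvability. The structure is elliptic outside a line, and the equation does not even have distribution solutions.

This contradicts the main theorem of \cite{CH2} in these degrees. As we understand it, the approach of \cite{ChT,CH2} relies on an approximate Poincar\'e lemma, with bounds that are polynomial in the inverse distance between the boundaries of two nested open sets. Such bounds do not hold for arbitrary open subsets of $\R^4$ (cf.\ Remark \ref{approx}). Our proof is direct and does not depend on this reading. It says nothing about real-analytic structures, or about the case $n=3$, $r=2$.

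The same mechanism works for $CR$ manifolds. We construct a compact real hypersurface in projective space which is $q$-concave at all points but one, and on which the Poincar\'e lemma fails in the small and large degrees other than $1$ and $n$ (cf.\ Theorem \ref{cr}). Its cohomology in these degrees is infinite dimensional and not Hausdorff. Thus one point where the Levi form vanishes can destroy the homotopy formulas of \cite{BLL}.

Finally, on a smoothly bounded pseudoconvex domain in complex Euclidean space, $\opa$ can be solved in $L^2$ (H\"ormander \cite{H2}) and with smoothness up to the boundary (Kohn \cite{K}). This is so even though bounded solutions may fail to exist on domains of finite type (Du \cite{D}). For weakly $q$-convex domains, results of this kind were obtained by Ho \cite{Ho}, Zampieri \cite{Z}, and Harrington and Raich \cite{HR}, under hypotheses stronger than a count of the nonnegative Levi eigenvalues. We show that some such hypothesis is needed: the theorems of H\"ormander and Kohn do not extend to the $q$-complete domains of Andreotti and Grauert \cite{AG} (cf.\ Corollary \ref{domain}).

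Non-solvability will be detected by the duality argument of H\"ormander \cite{H1}, as in \cite{AFN,CoT}, and we localize with Gaussian factors as in \cite{BT}. What differs is the obstruction. We twist the level sets $N$ times by the open book flow of the figure-eight knot. This does not change their topology, and it increases the derivatives of the structure only polynomially in $N$. But it multiplies a linking number by $\lambda^N$, where $\lambda=(3+\sqrt5)/2$. Exponential growth of homology classes in a mapping torus is classical, and it has been used to produce small eigenvalues of the Hodge Laplacian on $3$-manifolds (see Rudd \cite{Ru}).

\section{Failure of the Poincar\'e lemma}

In this section, smooth means of class $\cc^\infty$, and $M$ is a smooth manifold of dimension $m+n$ with a locally integrable structure of corank $m$. Locally, such a structure is given by smooth complex functions $Z_1,\dots,Z_m$, its first integrals, with $dZ:=dZ_1\wedge\dots\wedge dZ_m\ne0$. We use the following terminology.

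\begin{itemize}
\item[-] For $0\le r\le n$, an $(m,r)$-form is a form which is locally $dZ\wedge u$, with $u$ of degree $r$. If the coefficients of $u$ are distributions, we speak of an $(m,r)$-current. The complex of the structure consists of the $(m,r)$-forms and the exterior derivative $d$.

\item[-] A real hypersurface $M$ in a complex manifold of dimension $n+1$ carries the structure of corank $n+1$ given by the holomorphic coordinates. Its complex is the tangential Cauchy-Riemann complex. It is $q$-concave at a point if its Levi form there has at least $q$ positive and $q$ negative eigenvalues.

\item[-] A smooth function $\phi:\R^n\to\R$ defines a structure of corank one on $\R_x\times\R^n_y$, with first integral $Z=x+i\phi(y)$. Its complex is that of the vector fields $\pa_{y_j}-i\phi_{y_j}\pa_x$. It is elliptic where $d\phi\ne0$.
\end{itemize}

For a structure of corank one, we say that {\bf condition $T(r)$ is satisfied at $p$} if each sufficiently small neighborhood $U$ of $p$ contains a neighborhood $V$ of $p$ such that, for all $c\in Z(V)$, the map of reduced singular homology groups
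$$
\widetilde H_{r-1}\big(Z^{-1}(c)\cap V\big)\longrightarrow\widetilde H_{r-1}\big(Z^{-1}(c)\cap U\big)
$$
is zero. According to Treves' conjecture, this should imply that every smooth closed $(1,r)$-form defined near $p$ is the differential of a smooth $(1,r-1)$-form near $p$.

For a structure of any corank, we say that {\bf the complex is obstructed at $p$ in degree $r$} if there is a smooth $(m,r)$-form $f$ on $M$, with compact support, such that:

(i) $f$ is a $\cc^\infty$-limit of differentials of smooth $(m,r-1)$-forms with compact support, so that $df=0$;

(ii) on no neighborhood of $p$ is $f$ the differential of an $(m,r-1)$-current.

\begin{thm}\label{treves}
Let $n\ge4$. There exist a smooth function $\phi:\R^n\to\R$ and a homeomorphism $\Theta=(\Theta_1,\dots,\Theta_n)$ of $\R^n$, which fixes $0$ and is a diffeomorphism of $\R^n\setminus\{0\}$, such that $\phi=\Theta_n$ and the structure defined by $Z=x+i\phi(y)$ has the following properties.

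(i) Every point has a basis of neighborhoods in which all nonempty fibers of $Z$ are contractible. Hence condition $T(r)$ is satisfied at every point, for $1\le r\le n$ and with any coefficients.

(ii) The complex is obstructed at $0$ in each degree $2\le r\le n-1$.
\end{thm}

\begin{thm}\label{cr}
Let $q\ge2$ and $n\ge 2(q+2)^2+q+1$. There exist a smooth compact real hypersurface $M\subset\C\mathbb P^{n+1}$ and a point $p\in M$ such that:

(i) $M$ is $q$-concave at each point different from $p$, and its Levi form vanishes at $p$.

(ii) The tangential Cauchy-Riemann complex is obstructed at $p$ in the degrees
$$
2\le r\le q-1\qquad\text{and}\qquad n-q+1\le r\le n-1\,.
$$
In these degrees, the cohomology of the smooth $(n+1,r)$-forms on $M$ is infinite dimensional and not Hausdorff.
\end{thm}

We have not tried to optimize the bound on $n$. Both theorems rest on three lemmas. The first one contains all the topology, and it is proved in the Appendix. Set $\lambda=(3+\sqrt5)/2$, and note that $\lambda>2$.

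\begin{lem}\label{flow}
Let $k\ge3$ and let $B$ be the open unit ball of $\R^k$. There exist a smooth vector field $X$ and a smooth function $\psi:\R^k\to[0,1]$, both with compact support in $B$, such that the flow $\Psi_s$ of $X$ has the following properties.

(i) $\psi\circ\Psi_1=\psi$.

(ii) For each $1\le j\le k-2$ there are smooth real forms $a$ and $b$, of degrees $j$ and $k-1-j$, with compact support in $B$, such that
\begin{equation}\label{plateau}
\psi=1\ \text{ on }\supp da\,,\qquad\psi=0\ \text{ on }\supp db\,,
\end{equation}
and
\begin{equation}\label{link}
\int_{\R^k}\Psi_N^*a\wedge db=\lambda^N\,,\qquad N=0,1,2,\dots
\end{equation}
\end{lem}

By Gronwall's inequality and induction on $l$,
\begin{equation}\label{crude}
\big|\pa^\alpha_{s,t}\Psi_s(t)\big|\le e^{C_lN}\,,\qquad |\alpha|\le l,\quad t\in B,\quad |s|\le N,\quad N\ge1\,.
\end{equation}
The function $\psi(\Psi_s(t))$ is periodic in $s$, so it satisfies the much better estimate
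\begin{equation}\label{periodic}
\big|\pa^\alpha_{s,t}\,\psi(\Psi_s(t))\big|\le C_l\,,\qquad|\alpha|\le l,\quad t\in\R^k,\quad s\in\R\,.
\end{equation}

From now on $N$ runs over all sufficiently large integers, and constants are independent of $N$. Consider a sequence of functions or forms, indexed by $N$ and defined on subsets of a fixed coordinate domain. We call it {\em moderate} if its $\cc^l$-norms are $O(e^{\varepsilon N})$ for all $l$ and all $\varepsilon>0$. We call it {\em negligible} if, for each $l$, its $\cc^l$-norms are $O(e^{-\varepsilon N^2})$ for some $\varepsilon>0$.

\begin{lem}\label{mod}
Let $g_N$ be a moderate sequence of functions, and let $\omega_N$ be smooth forms with $\|\omega_N\|_{\cc^l}\le e^{C_lN}$ for all $l$. Then $e^{g_N}\omega_N$ is moderate in each of the following cases:

(a) $\omega_N$ is moderate and $\re g_N\le C$ on $\supp\omega_N$;

(b) $\re g_N\le C-N^2$ on $\supp\omega_N$.
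\end{lem}

\begin{proof}
Each derivative of $e^{g_N}$ is the product of $e^{g_N}$ and a polynomial in the derivatives of $g_N$. Now apply the Leibniz formula.
\end{proof}

\begin{lem}\label{crit}
Let $U$ be a coordinate neighborhood of $p\in M$ on which first integrals are given. Let $W_N\subset U$ be pairwise disjoint open sets such that each neighborhood of $p$ contains all but finitely many of them. Let $u_N$ and $v_N$ be smooth forms of degrees $j$ and $n-1-j$ with compact support in $W_N$. Suppose that $dZ\wedge du_N$ and $dZ\wedge dv_N$ are moderate, and that
\begin{equation}\label{pair}
\Big|\int_M dZ\wedge u_N\wedge dv_N\Big|\ge2^N
\end{equation}
for large $N$. Then the complex is obstructed at $p$ in the degrees $j+1$ and $n-j$.
\end{lem}

\begin{proof}
The series
\begin{equation}\label{datum}
f=\sum_Ne^{-N/2}\,dZ\wedge dv_N
\end{equation}
converges in $\cc^\infty$. Its partial sums are differentials of $(m,n-j-1)$-forms with compact support. Suppose that $f=d(dZ\wedge S)$ near $p$, where $S$ has distribution coefficients. On a smaller neighborhood these have finite order $l$. Since the $W_N$ are disjoint, we get, for large $N$,
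$$
e^{-N/2}2^N\le\Big|\int_Mf\wedge u_N\Big|=\big|\langle S,dZ\wedge du_N\rangle\big|\le C\|dZ\wedge du_N\|_{\cc^l}\,.
$$
As $2e^{-1/2}>1$, this contradicts the moderateness of $dZ\wedge du_N$. Hence the complex is obstructed in degree $n-j$. By Stokes' formula, \eqref{pair} is symmetric in $u_N$ and $v_N$. Exchanging them, we obtain the degree $j+1$.
\end{proof}

We fix a smooth even function $\chi:\R\to[0,1]$ with compact support in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. We also fix a smooth nondecreasing function $\gamma$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Finally we set
\begin{equation}\label{param}
\eta_N=e^{-\sqrt N}\,,\qquad\tau_N=N^2e^{\sqrt N}\,.
\end{equation}
Thus $\eta_N$ decreases faster than all powers of $1/N$, the sequence $\tau_N$ is moderate, and $\tau_N\eta_N=N^2$. Whenever Lemma \ref{mod} is used below, the bounds $\|\omega_N\|_{\cc^l}\le e^{C_lN}$ follow from \eqref{crude}.

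\begin{proof}[Proof of Theorem \ref{treves}]
We apply Lemma \ref{flow} with $k=n-1$ and write $y=(t,s)\in\R^k\times\R$. For $N\ge10$ we use the notations
$$
t'=N^3t\,,\qquad s'=N^3\Big(s-\frac1N\Big)\,,\qquad P_N(t,s)=\Psi_{N\chi(s')}(t')\,.
$$
The slabs $\{|s'|\le3\}$ are pairwise disjoint and lie in $\{s>0\}$. The boxes $R_N=\{|t'|<1,\ |s'|<2\}$ shrink to $0$.

\vspace{2mm}{\em Construction of $\phi$.} The function
$$
G(t,s)=\gamma(s+3)\psi(t)+\gamma(s-2)\big(1-\psi(t)\big)
$$
is nondecreasing in $s$. It equals $0$ for $s\le-3$, $\psi(t)$ for $|s|\le2$, and $1$ for $s\ge3$. Set
$$
E(y)=s\,e^{-1/|y|^2}\,,\qquad G_N(y)=G(t',s')\,,\qquad\phi_0=E+\sum_{N\ge10}\eta_NG_N\,.
$$
Since $\|G_N\|_{\cc^l}=O(N^{3l})$, the function $\phi_0$ is smooth. Moreover $\phi_0(0)=0$, $\pa_s\phi_0\ge\pa_sE>0$ outside $0$, and $\phi_0\to\pm\infty$ as $s\to\pm\infty$. Hence $\Theta_0(t,s)=(t,\phi_0(t,s))$ is a homeomorphism of $\R^n$ which fixes $0$ and is a diffeomorphism outside $0$.

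Define $\Xi(t,s)=(N^{-3}P_N(t,s),s)$ on $R_N$, and $\Xi(y)=y$ outside the union of the boxes. Then $\Xi$ maps each $R_N$ diffeomorphically onto itself and is the identity near its boundary. So $\Xi$ too is a homeomorphism of $\R^n$ which fixes $0$ and is a diffeomorphism outside $0$. We set
$$
\Theta=\Theta_0\circ\Xi\,,\qquad\phi=\Theta_n=E\circ\Xi+\sum_{N\ge10}\eta_N\,G_N\circ\Xi\,.
$$

Let us check that $\phi$ is smooth. On $R_N$ we have $G_N\circ\Xi=\psi(P_N)$. Outside $R_N$ we have $G_N\circ\Xi=G_N$, because $G_N$ is constant on each of the other boxes. By \eqref{periodic}, $\|G_N\circ\Xi\|_{\cc^l}=O(N^{4l})$, so the series converges in $\cc^\infty$. Further, $|y|^2\le2/N^2$ on $R_N$. Hence $E|_{R_N}$ is negligible and, by \eqref{crude}, so is $E\circ\Xi|_{R_N}$. Therefore $E\circ\Xi-E$ is the sum of a negligible sequence of smooth functions with compact supports in the $R_N$. It follows that $E\circ\Xi$ is smooth.

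We have also shown that, with $c_N=\sum_{\nu>N}\eta_\nu$,
\begin{equation}\label{local}
\phi=c_N+\eta_N\psi(P_N)+\text{negligible}\qquad\text{on }R_N\,.
\end{equation}

{\em Proof of (i):} Given $(x_0,y_0)$, take the neighborhoods $I\times\Theta^{-1}(B')$, where $I$ is an open interval centered at $x_0$ and $B'$ is an open ball centered at $\Theta(y_0)$. In such a neighborhood, each fiber of $Z$ is empty or homeomorphic to a hyperplane section of $B'$.

\vspace{2mm}{\em Proof of (ii):} Fix $1\le j\le n-3$, and let $a,b$ be as in Lemma \ref{flow}. On $W_N=\{|x|<1/N\}\times R_N$ we set
$$
Z_N=Z-ic_N\,,\qquad g_N^\pm=\pm i\tau_NZ_N-N^5Z_N^2\,.
$$
The sequences $g_N^\pm$ are moderate, and $dZ\wedge dg_N^\pm=0$. By \eqref{param} and \eqref{local},
\begin{equation}\label{real}
\re g_N^\pm=\mp N^2\psi(P_N)-N^5x^2+O(1)\,.
\end{equation}
Define
\begin{align*}
u_N&=e^{g_N^+}\,\chi(Nx)\,\chi(s'/2)\,P_N^*a\,,\\
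v_N&=e^{g_N^-}\,\chi(Nx)\,(t')^*b\wedge\chi(2s')\,ds'\,.
\end{align*}
These forms have degrees $j$ and $n-1-j$, and compact support in $W_N$. By the Leibniz formula, $dZ\wedge du_N$ is a sum of three terms.
\begin{itemize}
\item[-] In the term containing $d\chi(Nx)$ we have $N^5x^2\ge N^3/4$, and Lemma \ref{mod} (b) applies.
\item[-] In the term containing $d\chi(s'/2)$ we have $|s'|\ge1$. Hence $P_N=t'$, and Lemma \ref{mod} (a) applies.
\item[-] In the term containing $P_N^*da$ we have $\psi(P_N)=1$ by \eqref{plateau}, and Lemma \ref{mod} (b) applies.
\end{itemize}
Near the support of $v_N$ we have $P_N=\Psi_N(t')$, hence $\psi(P_N)=\psi(t')$. The form $dZ\wedge dv_N$ is a sum of two terms.
\begin{itemize}
\item[-] In the term containing $d\chi(Nx)$ we have $\re g_N^-\le N^2-N^3/4+O(1)$, and Lemma \ref{mod} (b) applies.
\item[-] In the term containing $(t')^*db$ we have $\psi(t')=0$ by \eqref{plateau}, and Lemma \ref{mod} (a) applies.
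\end{itemize}
Thus $dZ\wedge du_N$ and $dZ\wedge dv_N$ are moderate.

It remains to compute $I_N=\int dZ\wedge u_N\wedge dv_N$. The term containing $d\chi(Nx)$ contributes $O(e^{CN-N^3/2})$. In the other term all the differentials $dy_1,\dots,dy_n$ are already present, so $dZ$ may be replaced by $dx$. Hence
$$
I_N=\int\chi(Nx)^2e^{-2N^5Z_N^2}\,dx\wedge(t')^*(\Psi_N^*a\wedge db)\wedge\chi(2s')\,ds'+o(1)\,.
$$
On the support of this integrand, $\psi(P_N)=0$. So, by \eqref{local}, $Z_N=x+O(e^{-\varepsilon N^2})$ there, for some $\varepsilon>0$. Since the other factors are $O(e^{CN})$, replacing $Z_N$ by $x$ changes the integral by $o(1)$. Now \eqref{link} gives
$$
|I_N|=\lambda^N\int_\R\chi(2s)\,ds\int_\R\chi(Nx)^2e^{-2N^5x^2}dx+o(1)\ge C^{-1}N^{-5/2}\lambda^N\,.
$$
This exceeds $2^N$ for large $N$. By Lemma \ref{crit}, the complex is obstructed at $0$ in the degrees $j+1$ and $n-j$. As $j$ runs from $1$ to $n-3$, we obtain all the degrees from $2$ to $n-1$.
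\end{proof}

We turn to $CR$ manifolds. The variables $t$ will now be functions with indefinite Levi forms, and the amount of twisting will depend on the distance to the origin.

Let $q,n$ be as in Theorem \ref{cr}, and apply Lemma \ref{flow} with $k=q+1$. We denote the coordinates of $\C^{n+1}$ by
$$
Z=(z,\zeta,w)\in\C^k\times\C^{n-k}\times\C\,,\qquad x=\re w\,.
$$
Since $n-k\ge2(k+1)(q+2)$, we can select among the coordinates $\zeta$ disjoint groups $\zeta^{\nu,+}$ and $\zeta^{\nu,-}$, $0\le\nu\le k$, of $q+2$ coordinates each. Set
\begin{align*}
\sigma&=|z|^2+|\zeta|^2+x^2\,,\\
t_0&=|z|^2+|\zeta|^2-2|\zeta^{0,-}|^2\,,\\
t_\nu&=\re z_\nu+|\zeta^{\nu,+}|^2-|\zeta^{\nu,-}|^2\,,\qquad1\le\nu\le k\,,
\end{align*}
and $t=(t_1,\dots,t_k)$.

\begin{lem}\label{levi}
Let $F$ be a smooth real function and $\rho=\im w-F(t_0,t,\sigma)$. At each point of $\C^{n+1}$ where
\begin{equation}\label{cone}
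|F_\sigma|<\frac12\max_{0\le\nu\le k}|F_{t_\nu}|\,,
\end{equation}
the restriction of the complex Hessian of $\rho$ to $\ker\pa\rho$ has at least $q+1$ positive and $q+1$ negative eigenvalues.
\end{lem}

\begin{proof}
Let $L^{\nu,\pm}$ be the space of the vectors $V$ whose components outside the group $(\nu,\pm)$ vanish, and which are orthogonal to the value of $\zeta^{\nu,\pm}$ at the given point. It has dimension at least $q+1$. The forms $dw$, $\pa\sigma$, $\pa t_0,\dots,\pa t_k$ all vanish on it. Therefore $L^{\nu,\pm}\subset\ker\pa\rho$, and the second derivatives of $F$ do not contribute to the complex Hessian of $-\rho$ on this space. This Hessian equals
$$
(\pm F_{t_0}+F_\sigma)|V|^2\ \text{ on }L^{0,\pm}\,,\qquad(\pm F_{t_\nu}+F_{t_0}+F_\sigma)|V|^2\ \text{ on }L^{\nu,\pm}\,,\quad\nu\ge1\,.
$$
Let $\mu$ be the maximum in \eqref{cone}. If $|F_{t_0}|\ge\mu/2$, the Hessian is definite on $L^{0,+}$ and on $L^{0,-}$, with opposite signs. Otherwise $|F_{t_\nu}|=\mu>|F_{t_0}|+|F_\sigma|$ for some $\nu\ge1$, and the same is true for $L^{\nu,+}$ and $L^{\nu,-}$.
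\end{proof}

Let $e_1=(1,0,\dots,0)\in\R^k$. For the rest of this section we put
$$
t'=N^3\Big(t-\frac{e_1}N\Big)\,,\qquad P_N=\Psi_{N\chi(N\sigma)}(t')\,,\qquad\Omega_N=\Big\{|t'|<1,\ \sigma<\frac2N\Big\}\subset\C^{n+1}\,.
$$
For large $N$, the balls $\{|t'|<1\}\subset\R^k$ are pairwise disjoint. Hence so are the sets $\Omega_N$.

\begin{lem}\label{F}
There is a smooth real function $F$ such that $\phi=F(t_0,t,\sigma)$ has the following properties.

(i) $\phi=t_0$ where $\sigma\ge1$, and $\phi$ vanishes to infinite order where $\sigma=0$.

(ii) Inequality \eqref{cone} holds where $\sigma>0$.

(iii) On $\Omega_N$, the sequence $\phi-\eta_N\psi(P_N)$ is negligible.
\end{lem}

\begin{proof}
Let $\delta>0$ be small. Choose a smooth function $H:\R\to\R$ such that $H(u)=ue^{-1/u^2}$ near $0$, $H(u)=u$ for $|u|\ge\delta$, and $H'(u)>0$ for $u\ne0$. With $\chi_1=\chi/\int\chi$, set
$$
F^0(t_0,\sigma)=\int_\R H\Big(t_0+\frac{\sigma\xi}8\Big)\chi_1(\xi)\,d\xi\,.
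$$
This function is smooth and vanishes to infinite order at $(0,0)$. Differentiation under the integral sign gives
\begin{equation}\label{F0}
F^0_{t_0}>0\quad\text{and}\quad|F^0_\sigma|\le\frac18F^0_{t_0}\qquad\text{for }\sigma>0\,.
\end{equation}
Since $\chi_1$ is even, we have, for $\sigma>0$,
$$
F^0-t_0=\frac8\sigma\int_\R\big(H(u)-u\big)\,\chi_1\Big(\frac{8(u-t_0)}\sigma\Big)\,du\,.
$$
Hence the $\cc^1$-norm of $F^0-t_0$ on $\{\sigma\ge1/2\}$ is $O(\delta^2)$.

Next set
$$
F^1(t,\sigma)=\sum_{N\ge N_0}\eta_N\psi(P_N)\,.
$$
By \eqref{periodic}, this series converges in $\cc^\infty$, and its $\cc^1$-norm tends to $0$ as $N_0\to\infty$. The term of index $N$ is supported in $\{|t'|<1\}$. So the terms have disjoint supports, and $F^1$ vanishes to infinite order at $t=0$. The identity $\pa_s(\psi\circ\Psi_s)=X(\psi\circ\Psi_s)$ gives
$$
\pa_\sigma\big(\psi(P_N)\big)=\frac1N\,\chi'(N\sigma)\,X(t')\cdot\nabla_t\big(\psi(P_N)\big)\,,
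$$
and therefore
\begin{equation}\label{F1}
|F^1_\sigma|\le\frac C{N_0}\max_{1\le\nu\le k}|F^1_{t_\nu}|\,.
\end{equation}

We define
$$
F=t_0+\chi(\sigma)\big(F^0-t_0+F^1\big)\,.
$$
Then (i) holds. For $0<\sigma\le1/2$ we have $F=F^0+F^1$, and \eqref{cone} follows from \eqref{F0} and \eqref{F1} if $N_0$ is large. For $\sigma\ge1/2$, the function $F$ is $\cc^1$-close to $t_0$ if $\delta$ is small and $N_0$ is large, so \eqref{cone} holds again. This proves (ii).

On $\Omega_N$ we have $\phi-\eta_N\psi(P_N)=F^0(t_0,\sigma)$ and $|t_0|\le\sigma<2/N$. Only the values of $H$ on $[-3/N,3/N]$ are involved there, and (iii) follows.
\end{proof}

We fix this $\phi$ and set $\rho=\im w-\phi$. Let $1\le j\le q-1$, and let $a,b$ be the corresponding forms from Lemma \ref{flow}. With the holomorphic polynomial
$$
h_N=N^5\Big(\big(z_1-\tfrac1N\big)^2+z_2^2+\dots+z_k^2-w^2\Big)
$$
and $d\bar\zeta=d\bar\zeta_1\wedge\dots\wedge d\bar\zeta_{n-k}$, we define on $\C^{n+1}$
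\begin{align*}
u_N&=e^{i\tau_Nw}\,\chi(N\sigma/2)\,P_N^*a\,,\\
v_N&=e^{-i\tau_Nw+h_N}\,\chi(2N\sigma)\,(t')^*b\wedge\chi(N^4|\zeta|^2)\,d\bar\zeta\,.
\end{align*}
These forms have degrees $j$ and $n-1-j$, and they are supported in $\Omega_N$. Their supports meet each set $\{-C\le\rho\le0\}$ in a compact set.

\begin{lem}\label{forms}
(i) The sequence $dZ\wedge du_N$ is moderate on $\{-2\le\tau_N\rho\le0\}$, and the sequence $dZ\wedge dv_N$ is moderate on $\{-1\le\rho\le0\}$.

(ii) There are constants $A\in\C\setminus\{0\}$ and $\beta>0$ such that, uniformly for $-2\le\tau_Nc\le0$,
$$
\int_{\rho=c}dZ\wedge u_N\wedge dv_N=A\,N^{-\beta}\lambda^N+o(1)\,.
$$
\end{lem}

\begin{proof}
The exponents $i\tau_Nw$ and $-i\tau_Nw+h_N$ are holomorphic, so their differentials are annihilated by $dZ\wedge$. They are moderate on bounded sets.

By Lemma \ref{F} (iii), on $\Omega_N\cap\{-2\le\tau_N\rho\le0\}$ we have
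$$
\re(i\tau_Nw)=-N^2\psi(P_N)+O(1)\,.
$$
The form $dZ\wedge du_N$ is a sum of two terms. In the term containing $d\chi(N\sigma/2)$ we have $N\sigma\ge1$. Hence $P_N=t'$, and Lemma \ref{mod} (a) applies. In the term containing $P_N^*da$ we have $\psi(P_N)=1$, and Lemma \ref{mod} (b) applies.

Near the support of $v_N$ we have $P_N=\Psi_N(t')$, hence $\psi(P_N)=\psi(t')$. On this support $|t'|<1$ and $|\zeta|^2\le N^{-4}$, which implies
\begin{equation}\label{thin}
|\re z-e_1/N|\le2N^{-3}\,.
\end{equation}
For $-1\le\rho\le0$ we have, on $\Omega_N$,
$$
\tau_N\rho+N^5(\im w)^2\le\tau_N\rho+2N^5\rho^2+2N^5\phi^2\le C\,.
$$
It follows that, on $\supp v_N\cap\{-1\le\rho\le0\}$,
\begin{equation}\label{realv}
\re(-i\tau_Nw+h_N)\le N^2\psi(t')-N^5\big(|\im z|^2+x^2\big)+C\,.
\end{equation}
The differential of $\chi(N^4|\zeta|^2)d\bar\zeta$ is annihilated by $dZ\wedge$. So $dZ\wedge dv_N$ is also a sum of two terms. In the term containing $(t')^*db$ we have $\psi(t')=0$, and Lemma \ref{mod} (a) applies. The other term contains $d\chi(2N\sigma)$. If $|t'|<1$ and $|\zeta|^2\le N^{-4}$, then \eqref{thin} shows that, for large $N$,
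\begin{equation}\label{tail}
\sigma\ge\frac1{4N}\quad\Longrightarrow\quad N^5\big(|\im z|^2+x^2\big)\ge\frac{N^4}8\,.
\end{equation}
By \eqref{realv}, Lemma \ref{mod} (b) applies to this term. This proves (i).

On the hypersurface $\{\rho=c\}$ we use the global coordinates $(t',\im z,\zeta,x)$. The exponentials $e^{\pm i\tau_Nw}$ cancel in the integrand, and $\chi(N\sigma/2)=1$ on $\supp v_N$. By \eqref{tail}, the term containing $d\chi(2N\sigma)$ contributes $o(1)$. What remains is
$$
\int_{\rho=c}e^{h_N}\chi(2N\sigma)\chi(N^4|\zeta|^2)\;dz\wedge d\zeta\wedge dw\wedge(t')^*(\Psi_N^*a\wedge db)\wedge d\bar\zeta\,.
$$
This integrand contains all the differentials of $t'$, $\zeta$ and $\bar\zeta$. Modulo these, $dz_\nu=i\,d(\im z_\nu)$. Moreover
$$
w=x+ic+i\eta_N\psi(t')+\text{negligible}\,,
$$
and $\psi(t')=0$ on the support of the integrand. Since all the factors are $O(e^{CN})$, we may replace $w$ by $x+ic$ and $dw$ by $dx$, with an error $o(1)$. By \eqref{tail} we may then remove the factor $\chi(2N\sigma)$ and integrate over all $(\im z,x)\in\R^{k+1}$, again with an error $o(1)$.

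For fixed $t'$ and $\zeta$, the vector $\re z$ is fixed. By Cauchy's theorem, the Gaussian integral
$$
\int_{\R^{k+1}}e^{h_N(z,\,x+ic)}\,d(\im z)\,dx=\big(\pi N^{-5}\big)^{(k+1)/2}
$$
depends neither on $\re z$ nor on $c$. Integration in $\zeta$ gives a nonzero constant times $N^{-4(n-k)}$. Integration in $t'$ gives $\lambda^N$, by \eqref{link}. This proves (ii).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{cr}]
Outside a compact set, the smooth graph $\{\rho=0\}\subset\C^{n+1}$ coincides with the quadric $\{\im w=t_0\}$. The Hermitian form $t_0$ is nondegenerate and has at least $q+2$ eigenvalues of each sign. Hence the closure $M$ of this graph in $\C\mathbb P^{n+1}$ is a smooth compact hypersurface which is $q$-concave at its points at infinity. With $p=0$, assertion (i) now follows from Lemmas \ref{levi} and \ref{F}.

The sets $W_N=M\cap\Omega_N$ are pairwise disjoint and shrink to $0$. By Lemma \ref{forms} with $c=0$, the restrictions of $u_N$ and $v_N$ to $M$ satisfy the hypotheses of Lemma \ref{crit}. So the complex is obstructed at $0$ in the degrees $j+1$ and $n-j$, for all $1\le j\le q-1$. These include the degrees listed in (ii).

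In each of these degrees, the image of $d$ is not closed in the Fr\'echet space of smooth closed $(n+1,r)$-forms on $M$. By the open mapping theorem it has infinite codimension.
\end{proof}

The same forms show that, for $\opa$, solvability inside a domain does not imply solvability up to the boundary.

\begin{cor}\label{domain}
Let $q,n$ be as in Theorem \ref{cr}. There is a bounded domain $D\subset\C^{n+1}$ with smooth boundary and $0\in\pa D$ such that:

(i) The Levi form of $\pa D$ has at least $q$ positive eigenvalues at each point different from $0$. The domain $D$ has a smooth exhaustion function whose complex Hessian has at least $q+1$ positive eigenvalues everywhere. Thus $D$ is $(n-q+1)$-complete and, by \cite{AG}, $H^{0,r}(D)=0$ for $r\ge n-q+1$.

(ii) For each $n-q+1\le r\le n-1$ there is a $\opa$-closed $(0,r)$-form $f$, smooth on $\overline D$, such that for no neighborhood $U$ of $0$ does there exist a current $S$ on $U$ with $\opa S=f$ on $D\cap U$. In particular, this equation has no solution in $L^2(D)$, and none which is smooth on $\overline D$.
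\end{cor}

\begin{proof}
Let $\rho_1=|Z|^2-R^2$, where $R>0$ is so small that $\{\rho_1=0\}$ meets $\{\rho=0\}$ transversally and $\rho\ge-1$ on $\{\rho_1\le0\}$. Let $\kappa$ be a smooth convex function with $\kappa(u)=\max(u,0)$ for $|u|\ge\varepsilon$, and set
$$
\widetilde\rho=\rho+\kappa(\rho_1-\rho)\ge\max(\rho,\rho_1)\,.
$$
For small $\varepsilon$, the set $\{\widetilde\rho<0\}$ has smooth boundary, and $\widetilde\rho=\rho$ near $0$. Let $D$ be its component which has $0$ on the boundary. With $\kappa'=\kappa'(\rho_1-\rho)\in[0,1]$, we have
$$
i\pa\opa\widetilde\rho\ge(1-\kappa')\,i\pa\opa\rho+\kappa'\,i\pa\opa|Z|^2\,.
$$
By Lemmas \ref{levi} and \ref{F}, the complex Hessian of $\rho$ has at least $q+1$ positive eigenvalues where $\sigma>0$, and it vanishes where $\sigma=0$. So at each point the Hessian of $\widetilde\rho$ is nonnegative on some subspace of dimension $q+1$, and it is positive definite on this subspace unless $\sigma=\kappa'=0$. If $\kappa'=0$, then $\widetilde\rho=\rho$. Hence the only such exceptional point of $\pa D$ is $0$. This proves (i), with the exhaustion function $-\log(-\widetilde\rho)+|Z|^2$.

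For (ii) we identify $(0,r)$-forms with $(n+1,r)$-forms by means of $dZ$, and we take $j=n-r$. By Lemma \ref{forms} (i), the series \eqref{datum} converges in $\cc^\infty(\overline D)$ to a closed $(n+1,r)$-form $f$. Set
$$
\widetilde u_N=d\big(\gamma(\tau_N\rho+2)\big)\wedge u_N\,.
$$
The supports of these forms are compact, lie in $\Omega_N\cap\{-2\le\tau_N\rho\le-1\}$, and shrink to $0$. Thus they are contained in $D\cap U$ for large $N$. By Lemma \ref{forms} (i), the sequence $dZ\wedge d\widetilde u_N$ is moderate. By Lemma \ref{forms} (ii) and Fubini's theorem,
$$
\Big|\int_Df\wedge\widetilde u_N\Big|=e^{-N/2}\,\big|AN^{-\beta}\lambda^N+o(1)\big|\ge e^{-N/2}2^N
$$
for large $N$. If a current $S$ as in (ii) existed, it would have finite order $l$ near $0$, and the left hand side would be at most $C\|dZ\wedge d\widetilde u_N\|_{\cc^l}$. This is a contradiction.
\end{proof}

\section{Appendix}

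We use the following classical facts about the figure-eight knot $K\subset S^3$ (see \cite[Chapters 8 and 10]{Ro}).
\begin{itemize}
\item[-] There is a smooth fibration $\theta:S^3\setminus K\to\R/\mathbb Z$ whose fibers are once punctured tori. On a tubular neighborhood $K\times\{|\xi|<4\}$ of $K$, where $\xi\in\C$, it is given by $\theta=(\arg\xi)/2\pi$.
\item[-] The monodromy acts on the first homology of a fiber with characteristic polynomial $x^2-3x+1$, the Alexander polynomial of $K$. Its eigenvalues are therefore $\lambda$ and $\lambda^{-1}$.
\item[-] The linking pairing between the first homology groups of two distinct fibers is nondegenerate. Indeed, it is the Seifert form, whose determinant is $\pm1$ for a fibered knot.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{flow}]
We begin with $k=3$, $j=1$. Using a partition of unity, choose a vector field $Y$ on $S^3\setminus K$ such that $Y\theta=1$ and such that, on $\{0<|\xi|<3\}$, it generates the rotations $\xi\mapsto e^{2\pi is}\xi$. Let $\psi_0,\psi_1:S^3\to[0,1]$ be smooth functions which depend only on $|\xi|$ in the tubular neighborhood, with
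\begin{align*}
&\psi_0=0\ \text{ near }K\,,&&\psi_0=1\ \text{ outside }\{|\xi|<1\}\,,\\
&\psi_1=0\ \text{ on }\{|\xi|\le1\}\,,&&\psi_1=1\ \text{ outside }\{|\xi|<2\}\,.
\end{align*}
Let $\psi_2:\R/\mathbb Z\to[0,1]$ be smooth, equal to $1$ on $J=(-1/8,1/8)$ and to $0$ on $J+1/2$. Set
$$
X=\psi_0Y\,,\qquad\psi=\psi_1\cdot(\psi_2\circ\theta)\,.
$$
The flow $\Psi_s$ of $X$ preserves $\psi_1$, and $\theta\circ\Psi_s=\theta+s$ where $\psi_1\ne0$. Hence $\psi\circ\Psi_1=\psi$.

Remove a point of $K$ and identify the rest of $S^3$ with $\R^3$. Then $X$ and $\psi$ have compact support. The disjoint open sets
$$
O=\theta^{-1}(J)\setminus\{|\xi|\le2\}\,,\qquad O'=\theta^{-1}(J+1/2)\setminus\{|\xi|\le2\}
$$
are invariant under $\Psi_1$. We have $\psi=1$ on $O$ and $\psi=0$ on $O'$. Each of them is diffeomorphic to the product of a fiber and an interval, and $\Psi_1$ acts on its homology as the monodromy.

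By Poincar\'e duality, $H^2_c(O;\R)\cong H_1(O;\R)$. So there is a closed $2$-form $\alpha$ with compact support in $O$, whose class in $H^2_c(O;\R)$ is not zero, such that
$$
\Psi_N^*\alpha=\lambda^N\alpha+d\omega_N\,,\qquad N\ge0\,,
$$
where $\omega_N$ has compact support in $O$. Since $H^2_c(\R^3;\R)=0$, we can write $\alpha=da$, where $a$ has compact support in $\R^3$. In the same way, every closed $2$-form with compact support in $O'$ is of the form $db$, where $b$ has compact support. Up to sign, $\int a\wedge db$ is the linking number of the two dual homology classes. By nondegeneracy we can choose $b$ such that $\int a\wedge db=1$.

Then \eqref{plateau} holds. Since $\omega_N$ and $db$ have disjoint supports, Stokes' formula gives
$$
\int\Psi_N^*a\wedge db=\int\Psi_N^*\alpha\wedge b=\lambda^N\int\alpha\wedge b+\int\omega_N\wedge db=\lambda^N\,.
$$

Now let $k\ge3$ and $1\le j\le k-2$ be arbitrary. On $\R^3\times(\R/\mathbb Z)^{k-3}$, with angular coordinates $\vartheta_1,\dots,\vartheta_{k-3}$, let $X$ and $\psi$ be those of the first factor. The forms
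$$
a\wedge d\vartheta_1\wedge\dots\wedge d\vartheta_{j-1}\qquad\text{and}\qquad\pm\,b\wedge d\vartheta_j\wedge\dots\wedge d\vartheta_{k-3}
$$
have degrees $j$ and $k-1-j$. With the appropriate sign, they satisfy \eqref{plateau} and \eqref{link}. Repeated use of $\R\times\R/\mathbb Z\cong\R^2\setminus\{0\}$ shows that this manifold is diffeomorphic to an open subset of $\R^k$, hence to an open subset of $B$. All our objects have compact support, so we can transport them to $B$ and extend them by zero.
\end{proof}

\begin{rem}\label{approx}
The same flow shows that the primitive of an exact $2$-form on an open subset of $\R^4$ need not admit a bound which is polynomial in the inverse distance to the boundary. Take $k=3$, $j=1$, $P(t,s)=\Psi_{N\chi(s)}(t)$, and
\begin{align*}
U_N&=\{|t|<2,\ |s|<5\}\cap\big(\{\psi(P)<1\}\cup\{s<-2\}\big)\,,\\
V_N&=\{|t|<1,\ |s|<4\}\cap\big(\{\psi(P)<1/2\}\cup\{s<-3\}\big)\,.
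\end{align*}
By \eqref{periodic}, the distance from $V_N$ to $\pa U_N$ is at least $1/(CN)$. The smooth form $\omega=d\chi(s/2)\wedge a$ does not depend on $N$. By \eqref{plateau}, it equals $d\big(\chi(s/2)P^*a\big)$ on $U_N$.

In the coordinates $(P,s)$, the set $V_N$ is the union of $(B\cap\{\psi<1/2\})\times(-4,4)$ and $B\times(-4,-3)$, so it is contractible. Therefore every smooth primitive $u$ of $\omega$ on $V_N$ differs from $\chi(s/2)P^*a$ by an exact form. The fixed closed form $db\wedge\chi(2s)\,ds$ has compact support in $V_N$, and \eqref{link} gives
$$
\int_{V_N}u\wedge db\wedge\chi(2s)\,ds=\lambda^N\int_\R\chi(2s)\,ds\,.
$$
Hence $\sup_{V_N}|u|\ge\lambda^N/C$.
\end{rem}

\end{document}
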